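\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pn}[1]{\llbracket #1\rrbracket}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\J}{\mathcal J}

\title[Error estimates beyond shocks]{Optimal error estimates beyond shocks for finite volume approximations of nonlinear convection-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

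\begin{document}

\begin{abstract}
We prove error estimates for finite volume approximations of one-dimensional strictly hyperbolic systems, with or without viscosity, that remain valid through arbitrary shock interactions. The data have small total variation, and neither an entropy nor genuine nonlinearity is needed. The semidiscrete upwind scheme converges at the optimal rate $h^{1/4}$ in $L^2$, and its primitive converges uniformly at the optimal rate $h^{1/2}$. The same rates hold for fully discrete schemes of Godunov and Lax--Friedrichs type if a computable measure of wave crossing stays small. For the viscous problem we obtain an a posteriori bound whose constant depends neither on the viscosity nor on the final time. For third-order schemes that pass a computable test, it is of first order with shock layers only a fixed number of cells wide.
\end{abstract}

\maketitle

\section{Introduction}

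This paper is about error control for systems whose solutions contain shocks. We consider
\begin{equation}\label{eq:cd}
\partial_tu+\partial_xf(u)=\eps\,\partial_{xx}u,\qquad u(0,\cdot)=u_0,\qquad (t,x)\in[0,T]\times\R,
\end{equation}
with $u(t,x)\in\R^m$ and $\eps\ge0$. The flux is smooth and strictly hyperbolic near a state $u^*$, and $u_0$ has small total variation $\delta$. Nothing is assumed about the number or the structure of the shocks.

Our starting point is the work of Dedner, Giesselmann, Kwon and Pryer \cite{DGKP25}. They reconstruct a Lipschitz function from a numerical solution and bound the $L^2$ error by its residual, using relative entropy. For nonlinear problems the bound contains the exponential of the Lipschitz constant of the reconstruction. As they point out, its convergence is therefore not guaranteed once shocks have formed.

For scalar equations, error estimates beyond shocks rest on $L^1$ contraction \cite{Kuz76} or on estimates for the primitive \cite{CL84,NT92}. Much less is known for systems; see the survey \cite{Bre23}. Bianchini and Bressan \cite{BB05} proved uniform variation bounds and $L^1$ stability for \eqref{eq:cd}. Convergence rates are available for front tracking, for the Glimm scheme and for vanishing viscosity \cite{BY04,BHWY12}. Bianchini \cite{Bia03} proved convergence of the semidiscrete upwind scheme, and we know of no rate for it. Fully discrete schemes may amplify the total variation by an arbitrarily large factor \cite{BBJ06}, so it is natural to test their stability a posteriori. Bressan, Chiri and Shen \cite{BCS21} obtain in this way an $L^1$ estimator of order $h^{1/3}$, by checking the variation and tracing the large shocks. Related estimators are studied in \cite{GS23,GK23}.

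We measure errors by the size of their primitive,
\[
\|e\|_*:=\inf\{\|Z\|_{L^\infty(\R)}:\ \partial_xZ=e\}.
\]
If $e$ has bounded variation and a bounded primitive, it vanishes at $\pm\infty$, and an integration by parts gives
\begin{equation}\label{eq:interp}
\|e\|_{L^2}^2\le\|e\|_*\TV(e).
\end{equation}
Our main results are the following.
\begin{itemize}
\item[(i)] The semidiscrete upwind scheme satisfies, for $h\le t$,
\[
\|u_h(t)-u(t)\|_*\le C\delta(ht)^{1/2},\qquad\|u_h(t)-u(t)\|_{L^2}\le C\delta(ht)^{1/4}
\]
(Theorem~\ref{thm:semi}). No assumption is made on the numerical solution. Both rates are optimal, already for gas dynamics.
\item[(ii)] The same rates hold for Godunov and Lax--Friedrichs type schemes at a fixed CFL number, provided that the waves crossing a discrete characteristic have small total strength (Theorem~\ref{thm:full}). For the Godunov scheme this is a finite test on the given mesh.
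\item[(iii)] For $\eps>0$, an approximation that passes a similar test and has a small residual satisfies an a posteriori bound with a constant independent of $\eps$ and $T$ (Theorem~\ref{thm:apost}). For third-order schemes with $\eps$ proportional to $h$, the bound is $O(\delta h)$ uniformly in time (Corollary~\ref{cor:third}).
\end{itemize}

Our strategy is to integrate the equation for the primitive of the error along backward characteristics perturbed by physical or numerical diffusion. These paths are repelled by shocks of their own family and cross the other waves transversally, so they spend little time in shock layers. This yields (iii). It also shows that two numerical solutions whose mesh sizes differ by a relative amount $\sqrt{h/T}$ are only $O(\delta h)$ apart. We obtain (i) and (ii) by summing over a chain of such solutions, without ever inserting the exact solution into the scheme.

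Several ingredients are classical. Integrated variables come from the stability theory of viscous shocks \cite{Goo86}, and the count of waves crossing a characteristic goes back to \cite{GL70}. Lemma~\ref{lem:ito} is the basic estimate of the adjoint method \cite{Eva10}, and Lemma~\ref{lem:drift} is an analytic form of the change of measure for BMO martingales \cite{Kaz94}. Random characteristics for the upwind scheme appear in \cite{DL11}, and decoupling by a Riccati equation in \cite{Cha72}. The wave decompositions of \cite{BB05,Bia03} are quoted, not reproved.

The results have limitations. We treat small variation and scalar viscosity only, so the partially diffusive systems of \cite{DGKP25} are not covered. The fully discrete estimates are conditional, and we do not prove that a given computation passes the test. In view of \cite{BBJ06}, one should not expect every computation to pass it.

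Section~\ref{sec:schemes} introduces the schemes and the computable quantities, and Section~\ref{sec:gen} contains the general estimates along characteristics. Sections~\ref{sec:visc} and~\ref{sec:inv} treat the viscous and the inviscid problem. Two auxiliary lemmas are proved in the appendices.

\section{Numerical schemes and reconstructions}\label{sec:schemes}

Let $A=\mathrm Df$, with eigenvalues $\lambda_1<\dots<\lambda_m$. The right eigenvectors $r_i$ have unit length, and the left eigenvectors are normalized by $l_i(u)r_i(u^*)=1$. Let $\mathcal D_\delta$ be the convex set of functions with $\TV(u_0)\le\delta$ and $u_0(-\infty)=u^*$. Throughout, $\delta\le\delta_0$ with $\delta_0$ small. This threshold, the constants $c,C$, and the constants implied by $\lesssim$ and $O(\cdot)$ depend only on $f$ and the scheme, unless stated otherwise. A function is \emph{regular} if it is bounded together with all its derivatives.

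By \cite[Theorem 1]{BB05}, problem \eqref{eq:cd} with $u_0\in\mathcal D_\delta$ and $\eps>0$ has a global solution $S^\eps_tu_0$ of total variation at most $C\delta$. It depends Lipschitz continuously on $u_0$ in $L^1$, and it converges in $L^1_{\rm loc}$ to a weak solution $S^0_tu_0$ as $\eps\to0$.

\subsection{Finite volume schemes}
Let $x_k=kh$ and $t_n=n\tau$. We consider schemes
\begin{equation}\label{eq:scheme}
u_k^{n+1}=u_k^n-\frac\tau h(F_k^n-F_{k-1}^n),\qquad F_k^n=F(u_{k-s}^n,\dots,u_{k+s}^n),
\end{equation}
where $F$ is smooth, $F(u,\dots,u)=f(u)$, and $u_k^0$ is the mean of $u_0$ over $(x_{k-1},x_k)$. The discrete primitive is defined by
\[
U_k^0=\int_0^{x_k}u_0\,dx,\qquad U_k^{n+1}=U_k^n-\tau F_k^n .
\]
We denote its bilinear interpolant by $U_h$ and put $u_h=\partial_xU_h$, so that $u_h(t_n,\cdot)=u_k^n$ on $(x_{k-1},x_k)$. For grid functions we write
\[
\partial w=\frac{w(t+\tau,x)-w(t,x)}\tau,\qquad\nabla w=\frac{w(t,x)-w(t,x-h)}h .
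\]

Let $B_k(u)$ be the derivative of $F$ at $(u,\dots,u)$ with respect to the argument with offset $k$, and let $B_k=0$ for $|k|>s$. Then $\sum_kB_k=A$. The next assumption is used in Section~\ref{sec:inv}.

\begin{assumption}[Monotonicity in each characteristic field]\label{ass}
Near $u^*$ we have $B_kr_i=\beta_{ik}r_i$ with scalar functions $\beta_{ik}$. There is a finite set $\J\subset\mathbb Z\setminus\{0\}$ containing $-1$ such that $p_{ij}:=\beta_{i,j+1}-\beta_{ij}$ satisfies
\[
p_{ij}\ge c\ \ (j\in\J),\qquad p_{ij}=0\ \ (j\notin\J\cup\{0\}),\qquad\frac\tau h\sum_{j\in\J}p_{ij}\le1-c .
\]
\end{assumption}

\begin{remark}[Admissible schemes]
If $\lambda_1(u^*)>0$, the Godunov flux is the upwind flux $F_k^n=f(u_k^n)$, which satisfies the assumption when $\tau\lambda_m(u^*)<h$. Positive speeds can always be achieved by using a uniformly moving mesh. The Lax--Friedrichs flux $\frac12(f(u_k)+f(u_{k+1}))-\frac\alpha2(u_{k+1}-u_k)$ is admissible when $\max_i|\lambda_i(u^*)|<\alpha<h/\tau$. The \emph{semidiscrete upwind scheme} is
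\begin{equation}\label{eq:semi}
\dot u_k+h^{-1}\big(f(u_k)-f(u_{k-1})\big)=0,\qquad\lambda_1(u^*)>0 .
\end{equation}
It is the upwind discontinuous Galerkin method of degree zero. Our notation applies to it with $\tau=0$ and $\partial=\partial_t$.
\end{remark}

\subsection{Norms along characteristics}
To a regular function $v$ and a viscosity $\eps>0$ we associate the scalar operators
\[
L_i=\partial_t+\lambda_i(v)\partial_x-\eps\partial_{xx}.
\]
To a solution $v$ of a scheme satisfying Assumption~\ref{ass} we associate
\[
L_iw=\partial w+\sum_k\beta_{ik}(v)\nabla w(\cdot+kh)=\partial w-\frac1h\sum_{j\in\J}p_{ij}(v)\big(w(\cdot+jh)-w\big).
\]
In both cases, for bounded $g$, we set
\[
\pn g_i:=\sup_{t\le T,\ x}W(t,x),\qquad\text{where }L_iW=|g|,\quad W(0,\cdot)=0 .
\]
This is the largest expected integral of $|g|$ along a random backward $i$-characteristic.

\begin{definition}[Crossing variation]
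In the continuous and the discrete case, respectively,
\begin{align*}
\V_T[v]&:=\|v-u^*\|_\infty+\max_i\pn{L_iv}_i,\\
\V_T^h[v]&:=\|v-u^*\|_\infty+\max_i\Big(\pn{(A(v)-\lambda_i(v))\nabla v}_i+\big(h\pn{|\nabla v|^2}_i\big)^{1/2}\Big).
\end{align*}
\end{definition}

\begin{remark}[Interpretation and computability]
For a solution of \eqref{eq:cd} we have $L_iu=(\lambda_i-A)\partial_xu$, which does not see the $i$-th component of the gradient. So both quantities measure the waves of the other families that cross an $i$-characteristic. The number $\V^h_T$ is computed by $2m$ scalar recursions run alongside the scheme. In the continuous case, any supersolution of the scalar problem for $W$ gives an upper bound.
\end{remark}

The following consequence of \cite{BB05,Bia03} is proved in Appendix~\ref{app:exact}.

\begin{lemma}[Crossing variation of exact solutions]\label{lem:exact}
Let $u_0\in\mathcal D_\delta$ and $T>0$. If $\eps>0$ and $u_0$ is a mollified datum, then $\V_T[S^\eps u_0]\lesssim\delta$. The solution of \eqref{eq:semi} satisfies $\V_T^h\lesssim\delta$.
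\end{lemma}

\subsection{Decomposing the residual}
Let $\eps>0$, and let $v$ be a regular reconstruction of a numerical solution. We write its residual as
\begin{equation}\label{eq:res}
\partial_tv+\partial_xf(v)-\eps\partial_{xx}v=\partial_xG,\qquad G=G_0+\eps^2\partial_{xx}g,
\end{equation}
where $G$ is regular and $G_0,g,\partial_xg,\partial_{xx}g$ are bounded. One may always take $g=0$. The second term serves to exploit vanishing moments of the residual. With
\[
\N(w):=\eps\|w\|_\infty+\max_i\big(\eps\pn{|w|^2}_i\big)^{1/2},
\]
our estimator is
\[
\E:=\|v(0)-u_0\|_*+\eps\|v(0)-u_0\|_\infty+\max_i\pn{G_0}_i+\eps\|G_0\|_\infty+\sum_{k=0}^2\N(\eps^k\partial_x^kg).
\]

\section{General estimates along characteristics}\label{sec:gen}

The quantities $\V_T$, $\V_T^h$ and $\E/\eps$ are invariant under a common rescaling of $t$, $x$, $\eps$, $h$ and $\tau$. In this section we take $\eps=1$ or $h=1$. We consider operators
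\[
L=\partial_t+b\,\partial_x-\partial_{xx}\qquad\text{or}\qquad L=\partial-\sum_{j\in\J}p_j\Delta_j,\qquad\Delta_jw:=w(\cdot+j)-w,
\]
with $b$ regular, or with $c\le p_j\le C$ and $\tau\sum p_j\le1-c$. The associated norm is $\pn\cdot$, and we put $\Gamma(w)=|w_x|^2$ or $\Gamma(w)=\sum_j|\Delta_jw|^2$. No constant depends on $T$ or $\tau$.

By the maximum principle, $\pn\cdot$ is monotone, satisfies the Cauchy--Schwarz inequality, and $\pn1\le T$. Moreover,
\begin{equation}\label{eq:max}
\|w\|_\infty\le\|w(0)\|_\infty+\pn{Lw},\qquad\pn g\le2\|w\|_\infty+\pn E\quad\text{if }Lw=g+E,\ g\ge0 .
\end{equation}
The product rule reads
\begin{equation}\label{eq:prod}
L(wz)-wLz-zLw=-2w_xz_x\qquad\text{or}\qquad\tau\,\partial w\,\partial z-\sum_jp_j\Delta_jw\,\Delta_jz .
\end{equation}

\begin{lemma}[Gradient estimate]\label{lem:ito}
We have $\pn{\Gamma(w)}\lesssim\|w\|_\infty^2+\|w\|_\infty\pn{Lw}$.
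\end{lemma}

\begin{proof}
By \eqref{eq:max} it suffices to show that $L(w^2)\le-c\,\Gamma(w)+C\|w\|_\infty|Lw|$. In the continuous case this follows at once from \eqref{eq:prod}. In the discrete case, $\partial w=Lw+S$ with $S=\sum p_j\Delta_jw$. We have $\tau S^2\le(1-c)\sum p_j|\Delta_jw|^2$ and $\tau|S|+\tau|Lw|\lesssim\|w\|_\infty$, and \eqref{eq:prod} applies again.
\end{proof}

\begin{lemma}[Change of coefficients]\label{lem:drift}
Let $L'$ be a second operator of the same kind, with norm $\pn\cdot'$. Put $\gamma^2=\pn{|b-b'|^2}$ or $\gamma^2=\pn{|p-p'|^2}$. If $\gamma$ is small, then $\big|\pn g-\pn g'\big|\lesssim\gamma\pn g'$ for all $g$.
\end{lemma}

\begin{proof}
Let $L'W=|g|$, $W(0)=0$, $M=\pn g'$ and $H^2=\pn{\Gamma(W)}$. Then $\pn{LW-|g|}\le\gamma H$, so that $|M-\pn g|\le\gamma H$. Lemma~\ref{lem:ito} gives $H^2\lesssim M^2+\gamma MH$, whence $H\lesssim M$.
\end{proof}

\begin{lemma}[Translations]\label{lem:shift}
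Let $L=L_i$ belong to a function $v$ with $\V_T[v]\le\delta$ or $\V^h_T[v]\le\delta$. Then
\[
\pn{g(\cdot,\cdot+z)}\le2e^{C\delta|z|}\pn g
\]
for all $z\in\R$ or $z\in\mathbb Z$, respectively. In the continuous case, $\pn{|v_x|^2}\lesssim\delta^2$. In the discrete case, $\pn{g(\cdot\pm\tau,\cdot)}\lesssim\pn g$, where $g$ is extended by zero.
\end{lemma}

\begin{proof}
Translating both $g$ and the coefficients of $L$ does not change the norm. So we only have to compare $L$ with its translates, by Lemma~\ref{lem:drift}.

In the continuous case, Lemma~\ref{lem:ito} for $v-u^*$ gives $\pn{|v_x|^2}\lesssim\delta^2$. The function $\chi(z)=\pn{|v_x(\cdot,\cdot+z)|^2}$ is continuous. For a translation by $|z|\le1$ we have $\gamma^2\lesssim\sup_{|y|\le|z|}\chi(y)$, and $\chi(z)\le(1+C\gamma)\chi(0)$ as long as $\gamma$ is small. By continuity, $\chi\le2\chi(0)$ on $[-1,1]$. These translations thus have norm at most $1+C\delta$, and we iterate.

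In the discrete case, translation by $-1$ changes the coefficients by $O(|\nabla v|)$, so $\gamma\lesssim\delta$. Since Lemma~\ref{lem:drift} is two-sided, this covers both directions. By \eqref{eq:scheme}, translation by one time level changes the coefficients by a multiple of neighbouring values of $|\nabla v|$. Again $\gamma\lesssim\delta$, and we apply Lemma~\ref{lem:drift} on $[0,T-\tau]$.
\end{proof}

Next we diagonalize the equation for the primitive. The eigenvectors $l_i(v)$ would leave first-order coupling terms, which a Riccati equation removes exactly.

\begin{lemma}[Decoupling]\label{lem:gauge}
Let $v$ be regular with $\V_T[v]\le\delta$. There are regular row vectors $\ell_i=l_i(v)+q_i$ with
\[
\|q_i\|_\infty\lesssim\delta,\qquad\pn{|q_i|^2+|\partial_x\ell_i|^2}_i\lesssim\delta^2,
\]
and with the following property. If $Z$ is regular and $Z_t+A(v)Z_x-Z_{xx}=R$, then $a_i=\ell_iZ$ satisfies
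\begin{equation}\label{eq:gauge}
\pn{L_ia_i-\ell_iR}_i\lesssim\delta\Big(\|Z\|_\infty+\pn{|\partial_xa_i|^2}_i^{1/2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $i$ and write $b=\lambda_i(v)$, $r^*=r_i(u^*)$ and $l^*=l_i(u^*)$. We look for $\ell$ with $\ell r^*=1$ and
\begin{equation}\label{eq:ric}
\ell_x=\Phi(v,\ell):=\tfrac12\big(\tilde b\,\ell-\ell A(v)\big),\qquad\tilde b:=\ell A(v)r^* .
\end{equation}
The map $\Phi$ takes values in $P=\{q:qr^*=0\}$, and $\Phi(v,l_i(v))=0$. Its derivative in $\ell$ at $(u^*,l^*)$ is the map $\Lambda q=\frac12q(\lambda_i(u^*)-A(u^*))$ on $P$, whose eigenvalues are real and nonzero. Hence $\partial_x-\Lambda$ is invertible on bounded functions, with a kernel bounded by $Ce^{-2\alpha|x|}$ for some $\alpha>0$. Put $K(x)=e^{-\alpha|x|}$. Since $e^{-2\alpha|\cdot|}*K\lesssim K$, iteration shows that for bounded $P$-valued $y$,
\begin{equation}\label{eq:dich}
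|y_x-\Lambda y|\le C\delta|y|+E\quad\Longrightarrow\quad|y|\lesssim K*E .
\end{equation}
The contraction principle gives a unique solution of \eqref{eq:ric} with $|\ell-l^*|\lesssim\delta$. It is regular, by the implicit function theorem in $t$ and by \eqref{eq:ric} in $x$.

The function $q=\ell-l_i(v)$ satisfies $|q_x-\Lambda q|\lesssim\delta|q|+|v_x|$, so $|q|\lesssim K*|v_x|$. Also $|\ell_x|+|b-\tilde b|\lesssim|q|$. By Lemma~\ref{lem:shift}, convolution with $K$ is bounded for $\pn\cdot$, so $\pn{|q|^2}\lesssim\delta^2$.

Let $\kappa=L\ell$, which takes values in $P$. By \eqref{eq:ric} and the chain rule,
\[
\kappa_x=L\big(\Phi(v,\ell)\big)+b_x\ell_x=\Lambda\kappa+O\big(\delta|\kappa|+|Lv|+|v_x|^2+|q|^2\big).
\]
Thus \eqref{eq:dich} gives $\pn\kappa\lesssim\delta$. Finally, \eqref{eq:prod} and \eqref{eq:ric} yield
\[
La=\kappa Z+\ell R+(b\ell-\ell A(v)-2\ell_x)Z_x=\kappa Z+\ell R+(b-\tilde b)(a_x-\ell_xZ),
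\]
and \eqref{eq:gauge} follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}[Linearized stability]\label{prop:lin}
In the setting of Lemma~\ref{lem:gauge},
\[
\|Z\|_\infty\lesssim\|Z(0)\|_\infty+\max_i\pn R_i .
\]
\end{proposition}

\begin{proof}
Let $X=\|Z\|_\infty+\max_i\pn{|\partial_xa_i|^2}_i^{1/2}$. Since $\ell_i$ is close to $l_i(u^*)$, we have $|Z|\lesssim\max_i|a_i|$. Then \eqref{eq:gauge}, \eqref{eq:max} and Lemma~\ref{lem:ito} give $X\lesssim\|Z(0)\|_\infty+\max_i\pn R_i+\delta X$, and the last term is absorbed.
\end{proof}

\section{The viscous problem}\label{sec:visc}

We first record a stability estimate for exact solutions. It will allow us to pass from an artificial viscosity to the physical one.

\begin{proposition}[Stability estimate for exact solutions]\label{prop:exact}
For $u_0,w_0\in\mathcal D_\delta$ and $\eps,\eps',t\ge0$,
\[
\|S_t^\eps u_0-S_t^{\eps'}w_0\|_*\lesssim\|u_0-w_0\|_*+\delta\,|\sqrt\eps-\sqrt{\eps'}|\,\sqrt t .
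\]
\end{proposition}

\begin{proof}
The norm $\|\cdot\|_*$ is lower semicontinuous under distributional convergence and does not increase under mollification. So we may assume that $\eps,\eps'>0$ and that the data are mollified. We join $(u_0,\eps)$ to $(w_0,\eps')$ by a line segment, which we divide into $n$ equal parts.

Let $u,\tilde u$ be the solutions at two consecutive nodes, with viscosities $\sigma,\tilde\sigma$. By standard parabolic theory, $\tilde u-u=O(1/n)$ in $W^{1,\infty}$ on $[0,t]$, with a constant that may depend on everything except $n$. In the same sense, a primitive $Z$ of $\tilde u-u$ solves
\[
Z_t+A(u)Z_x-\sigma Z_{xx}=(\tilde\sigma-\sigma)u_x+O(n^{-2}).
\]
Lemmas~\ref{lem:exact} and~\ref{lem:shift} give, after rescaling, $\pn{u_x}_i\le(t\pn{|u_x|^2}_i)^{1/2}\lesssim\delta\sqrt{t/\sigma}$. We apply Proposition~\ref{prop:lin}, sum over the nodes, and let $n\to\infty$.
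\end{proof}

The part of the residual with vanishing moments is handled by the next lemma, which is proved in Appendix~\ref{app:fisher}.

\begin{lemma}[Residuals with vanishing moments]\label{lem:fisher}
Let $\eps=1$ and $\V_T[v]\le\delta$, and let $\varphi$ be regular. The solution of $L_iw=\varphi\,g_{xx}$, $w(0)=0$, satisfies
\[
\|w\|_\infty\lesssim\Big(\|\varphi\|_\infty+\pn{|\varphi_x|^2}_i^{1/2}\Big)\sum_{k=0}^2\N(\partial_x^kg).
\]
\end{lemma}

\begin{theorem}[A posteriori error bound]\label{thm:apost}
There are $\delta_0,C>0$, depending only on $f$, with the following property. Let $\eps,T>0$ and $u_0\in\mathcal D_{\delta_0}$, and let $u=S^\eps u_0$. Let $v$ be regular and satisfy \eqref{eq:res}. If $\V_T[v]\le\delta_0$ and $\E\le\delta_0\eps$, then for all $t\le T$,
\[
\|u(t)-v(t)\|_*+\eps\|u(t)-v(t)\|_\infty\le C\E,\qquad\|u(t)-v(t)\|_{L^2}^2\le C\E\big(\delta_0+\TV(v(t))\big).
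\]
\end{theorem}

\begin{proof}
The second bound follows from the first and \eqref{eq:interp}. We take $\eps=1$ and $\delta=\delta_0$. By approximation we may assume that $u_0$ is mollified. Let $e=v-u$, so that $\|e\|_\infty\lesssim\delta$. There is a regular primitive $Z$ of $e$ with $\|Z(0)\|_\infty\le\E$ and
\begin{equation}\label{eq:Z}
Z_t+A(v)Z_x-Z_{xx}=G+Q,\qquad|Q|\lesssim|e|^2 .
\end{equation}
All operators and norms refer to $v$. With $a_i=\ell_iZ$ as in Lemma~\ref{lem:gauge}, put
\[
X=\|Z\|_\infty+\|e\|_\infty+\max_i\pn{|\partial_xa_i|^2}_i^{1/2},\qquad Y=\max_i\pn{|e|^2}_i^{1/2}.
\]
We claim that, as long as $Y$ is below a small fixed constant,
\begin{equation}\label{eq:boot}
X\lesssim\E+Y^2,\qquad Y^2\lesssim\delta X+X^2+\E^2 .
\end{equation}
Both $X$ and $Y$ depend continuously on the final time, and initially $X\lesssim\E$ and $Y=0$. So \eqref{eq:boot} implies $X\lesssim\E$ by a continuity argument, which proves the theorem.

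\emph{The bound for $X$.} By \eqref{eq:gauge} and \eqref{eq:Z},
\[
L_ia_i=\ell_ig_{xx}+E_i,\qquad\pn{E_i}_i\lesssim\E+Y^2+\delta X .
\]
Lemma~\ref{lem:fisher} with $\varphi=\ell_i$ gives $\|Z\|_\infty\lesssim\E+Y^2+\delta X$. Next, we use $L_i(a_i^2)=2a_iL_ia_i-2|\partial_xa_i|^2$ and the same lemma with $\varphi=a_i\ell_i$, to obtain
\[
\pn{|\partial_xa_i|^2}_i\lesssim\|Z\|_\infty^2+X(\E+Y^2+\delta X).
\]
Finally, $Z_t-Z_{xx}=G+O(|e|)$. Duhamel's formula for the heat equation, on time intervals of small fixed length, gives
\[
\|e\|_\infty\lesssim\|e(0)\|_\infty+\|Z\|_\infty+\|G\|_\infty\lesssim\E+\|Z\|_\infty .
\]
These three estimates imply the first part of \eqref{eq:boot}.

\emph{The bound for $Y$.} Since $Y$ is small, Lemma~\ref{lem:drift} shows that the norms defined by $u$ and by $v$ are equivalent. By Lemmas~\ref{lem:exact} and~\ref{lem:shift}, we get $\pn{|u_x|^2}_i\lesssim\delta^2$ and $\pn{L_iu}_i\lesssim\delta+\delta Y$. Thus $\pn{L_ie}_i\lesssim\delta$, and Lemma~\ref{lem:ito} gives $\pn{|e_x|^2}_i\lesssim\delta X$.

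Put $\xi=(\lambda_i(v)-A(v))e$. By the product rule, $\pn{L_i\xi}_i\lesssim\delta$ and $\pn{|\xi_x|^2}_i\lesssim\delta X$. Equation \eqref{eq:Z} reads $L_iZ=\xi+G+Q$, so
\[
L_i(\xi\cdot Z)=|\xi|^2+\xi\cdot(G+Q)+Z\cdot L_i\xi-2\xi_x\cdot e .
\]
Since $\pn{|G|^2}_i\lesssim\E^2$, we infer from \eqref{eq:max} that
\[
\pn{|\xi|^2}_i\lesssim X^2+\E^2+\delta Y^2+\delta X+(\delta X)^{1/2}Y .
\]
By strict hyperbolicity, $|e|\lesssim|\xi|+|l_i(v)e|$. Moreover $l_i(v)e=\partial_xa_i-(\partial_x\ell_i)Z-q_ie$, so $\pn{|l_i(v)e|^2}_i\lesssim X^2$. Absorbing the terms containing $Y$ gives the second part of \eqref{eq:boot}.
\end{proof}

We now show that the estimator is of first order when shock layers are only a fixed number of cells wide. Fix the ratio $\tau/h$ and a number $\mu>0$. We say that \eqref{eq:scheme} is \emph{of third order with viscosity $\mu h$} if its linearization at each constant state $\bar u$ is exact for the solutions of
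\[
w_t+A(\bar u)w_x=\mu h\,w_{xx}
\]
that are cubic polynomials in $x$. An example is any explicit third-order Runge--Kutta method applied with the numerical flux
\[
\tfrac1{12}\big({-f(u_{k-1})}+7f(u_k)+7f(u_{k+1})-f(u_{k+2})\big)-\mu(u_{k+1}-u_k).
\]

Let $\omega$ be the cubic B-spline convolved with a mollifier, supported in $(-3,3)$. It satisfies $\sum_kp(k)\omega(x-k)=(\omega*p)(x)$ for cubic polynomials $p$. We reconstruct
\[
V(t,x)=\sum_{n,k}U_k^n\,\omega(t/\tau+3-n)\,\omega(x/h-k),\qquad v=\partial_xV .
\]
We also put $d=|u_{k+1}^n-u_k^n|$ on $[t_n,t_{n+1})\times[x_k,x_{k+1})$.

\begin{corollary}[Fully discrete a posteriori error bound]\label{cor:third}
Let the scheme be of third order with viscosity $\mu h$, and let $u_0\in\mathcal D_\delta$. Suppose that the computed solution satisfies
\[
\sup_{t_n\le T+6\tau,\ k}|u_k^n-u^*|\le\delta,\qquad\V_T[v]\le\delta,\qquad\max_i\pn{d^2}_i\le\delta^2h,
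\]
where the norms are formed with the viscosity $\mu h$. Then for all $\eps\ge0$ and $t\le T$,
\[
\|u_h(t)-S_t^\eps u_0\|_*\lesssim\delta h+\delta\,|\sqrt{\mu h}-\sqrt\eps|\,\sqrt t .
\]
\end{corollary}

\begin{proof}
Take $h=1$ and $G=V_t+f(V_x)-\mu V_{xx}$. Let $d^\sharp$ denote a sum of finitely many spatial translates of $d$. On the cell with indices $(n,k)$, the value $G(t,x)$ is a smooth function of finitely many $u^n_{k+j}$. This function depends periodically on $(t,x)$, with periods $\tau$ and $1$, and it vanishes at constant states.

Its linearization at a constant state vanishes if $u^n_{k+j}$ is quadratic in $j$. Indeed, the primitive is then cubic and solves the same linearized scheme. It is therefore the sample of an exact polynomial solution, and its reconstruction is a translate of a convolution of that solution. Hence
\[
G=\sum_jc_j(t,x,u_k^n)\big(u^n_{k+j+2}-3u^n_{k+j+1}+3u^n_{k+j}-u^n_{k+j-1}\big)+O\big((d^\sharp)^2\big),
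\]
with matrices $c_j$ that are bounded, periodic in $(t,x)$ and smooth in the last argument. Put
\[
\tilde g=\sum_jc_j(t,x,u_k^n)(u^n_{k+j+1}-u^n_{k+j}),\qquad g=\mu^{-2}(1-|\cdot|)_+*\tilde g .
\]
Then $\mu^2g_{xx}=\tilde g(\cdot+1)-2\tilde g+\tilde g(\cdot-1)$. So \eqref{eq:res} holds with $|G_0|\lesssim(d^\sharp)^2$ and $|\partial_x^kg|\lesssim d^\sharp$ for $k\le2$.

The function $U_h-u^*x+f(u^*)t$ has gradient $O(\delta)$. It follows that $\|v(t)-u_h(t)\|_*\lesssim\delta$, and that the initial terms in $\E$ are $O(\delta)$. By Lemma~\ref{lem:shift}, $\E\lesssim\delta$. Theorem~\ref{thm:apost} gives the claim for $\eps=\mu$, and Proposition~\ref{prop:exact} gives it for all $\eps$.
\end{proof}

\begin{remark}[Other norms]
Suppose also that $\TV(u_h(t))\lesssim\delta$. By \eqref{eq:interp}, the $L^2$ error is $O(\delta\sqrt h)$ uniformly in time when $\eps=\mu h$. For $h\le t$ it is $O(\delta(ht)^{1/4})$, uniformly in $0\le\eps\le\mu h$. If all fields are genuinely nonlinear, then $\|S_t^\eps u_0-S_t^0u_0\|_{L^1}=O((1+t)\sqrt\eps\,|\log\eps|)$ by \cite{BY04}. The distance from the inviscid solution is then $O(\sqrt h\,|\log h|)$ in $L^1_{\rm loc}$, and no shock has to be located.
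\end{remark}

\section{The inviscid problem}\label{sec:inv}

The residual of a first-order scheme is too large for Theorem~\ref{thm:apost}. We compare the scheme with itself instead.

\begin{proposition}[Stability estimate for neighbouring discretizations]\label{prop:step}
Let $v,v'$ be the solutions of \eqref{eq:scheme} with the same flux $F$, the same datum $u_0\in\mathcal D_\delta$, and steps $(\tau,h)$ and $(\tau',h')$. Let Assumption~\ref{ass} hold for both, and suppose that
\[
0<\tau\le\tau',\qquad h\le h',\qquad(\tau'-\tau)+(h'-h)\le h\sqrt{h/T},\qquad h\le cT .
\]
If $\V^h_{2T}[v]\le\delta$ and $\V^{h'}_{2T}[v']\le\delta$, then the interpolated primitives differ by at most $C\delta h$ on $[0,T]\times\R$. The constant does not depend on $\tau$ or $\tau'$.
\end{proposition}

\begin{proof}
We take $h=1$ and put $\theta=T^{-1/2}$, which is small. Primes refer to the second discretization, and $U,U'$ are the discrete primitives. Let $I$ denote bilinear interpolation from the primed grid. On the unprimed grid we define
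\[
w=\nabla IU',\qquad Z=U-IU',\qquad e=\nabla Z=v-w .
\]
Since $w$ is an average of nearby values of $v'$, we have $|e|\lesssim\delta$. Also $|Z(0)|\lesssim\delta$.

For a function $g$ on the unprimed grid, $g^\sharp(t,x)$ is the sum of $|g|$ over the nodes at time $t$ within a fixed distance of $x$. For a function on the primed grid, the sum extends over the two time levels enclosing $t$. By Lemma~\ref{lem:shift}, the fixed distance may be enlarged at the cost of a constant. We fix $i$, write $L=L_i$ and $\beta_k=\beta_{ik}$, and put
\[
D=(\nabla v)^\sharp+(\nabla'v')^\sharp,\qquad P=\big((A(v)-\lambda_i(v))\nabla v\big)^\sharp+\big((A(v')-\lambda_i(v'))\nabla'v'\big)^\sharp .
\]
Unprimed norms are taken over $[0,T_1]$, where $T_1\le T+\tau$ is a grid time, and primed norms over $[0,T_1+2\tau']$. Let $Y=\max_i\pn{|e|^2}_i^{1/2}$, and assume for now that $Y\le1$.

\emph{Step 1: interpolation.} The operator $I$ commutes with $\partial'$ and $\nabla'$. A difference quotient of $I\phi$ is an average of its piecewise constant slope. Hence
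\begin{equation}\label{eq:I}
\nabla I\phi(t,x+k)=I\nabla'\phi(t,x+kh')+O\big(\theta(\nabla'\nabla'\phi)^\sharp\big),\qquad\partial I\phi=\tilde I\partial'\phi .
\end{equation}
Here $\tilde I$ is a convex combination of the same four nodes as $I$. It has the same weights in space, and its weights in time differ by at most $(\tau'-\tau)/\tau'$. So $|\tilde I\psi-I\psi|\lesssim\theta|\partial'\psi|$, the right side being evaluated at the two lower nodes.

We apply this to $U'$ and expand $F$ to first order about the state $w(t,x)$. Since the linear terms commute with $I$, we find
\begin{equation}\label{eq:G}
G:=\partial IU'+F\big(w(\cdot-s),\dots,w(\cdot+s)\big)=O(\theta D+D^2).
\end{equation}

\emph{Step 2: transfer between the grids.} We claim that $\pn{g^\sharp}\lesssim\pn g'$ for all $g$ on the primed grid. Let $N$ be the best constant. It is finite, because $\tau'|g|\le\pn g'$ at all nodes involved.

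Let $\pn g'=1$. Choose a finite sum $g_1$ of translates of $|g|$ in space and time such that $\tilde Ig_1\ge g^\sharp$. By Lemma~\ref{lem:shift}, $\pn{g_1}'\lesssim1$. Let $L'W=g_1$ and $W(0)=0$. Then $\|W\|_\infty\lesssim1$, and $\pn{|\nabla'W|^2}'\lesssim1$ by Lemma~\ref{lem:ito}. We have
\[
\partial'W=g_1-\psi,\qquad\psi=\sum_k\beta_k(v')\nabla'W(\cdot+kh'),\qquad|\partial'\psi|\lesssim g_1^\sharp+(\nabla'W)^\sharp,
\]
the last bound holding at the two lower nodes. The values of $\beta_k(v')$ at the four nodes differ from $\beta_k(v(t,x))$ by $O(|e|+(\nabla'v')^\sharp)$. So \eqref{eq:I} gives
\[
L(IW)=\tilde Ig_1+O\Big(\theta g_1^\sharp+\big(\theta+|e|+(\nabla'v')^\sharp\big)(\nabla'W)^\sharp\Big).
\]
By \eqref{eq:max}, the Cauchy--Schwarz inequality and the definition of $N$,
\[
N\lesssim1+\theta N+\big(\theta\sqrt T+Y+\delta\sqrt N\big)\sqrt N .
\]
Hence $N\lesssim1$. In particular,
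\begin{equation}\label{eq:PD}
\pn P\lesssim\delta,\qquad\pn{D^2}\lesssim\delta^2,\qquad\pn{\theta D}\lesssim\theta\sqrt T\,\delta\lesssim\delta .
\end{equation}

\emph{Step 3: the error equation.} By Assumption~\ref{ass}, $|(B_k-\beta_k)y|\lesssim|(A-\lambda_i)y|$ for all vectors $y$. The scheme therefore gives
\[
Lv=-\sum_k(B_k(v)-\beta_k(v))\nabla v(\cdot+k)+O(D^2)=O(P+D^2).
\]
The difference $\nabla w$ is a bounded linear combination of nearby values of $\nabla'v'$. So \eqref{eq:G} gives in the same way $Lw=O(P+D^2+|e|D+\theta D)$. By \eqref{eq:PD} and the chain rule,
\begin{equation}\label{eq:Psi}
\pn{L\Psi(v,w)}\lesssim\delta\qquad\text{for each fixed smooth function }\Psi .
\end{equation}
Subtracting \eqref{eq:G} from the equation for $U$, we get
\[
LZ=-\sum_k(B_k(v)-\beta_k(v))\,e(\cdot+k)+O(|e|^2+D^2+\theta D).
\]
Replacing $e(\cdot+k)$ by $e$ causes an error $O(P+D^2+|e|D)$. Thus
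\[
LZ=\xi+R,\qquad\xi:=(\lambda_i(v)-A(v))e,\qquad\pn R\lesssim\delta+Y^2 .
\]
Moreover $|\partial Z|+|\Delta_jZ|\lesssim|e|+D$, while all first differences of $v$ and $w$ are $O(D)$.

\emph{Step 4: closing the estimate.} Put $a_i=l_i(v)Z$ and $X=\|Z\|_\infty+\max_i\pn{|\nabla a_i|^2}_i^{1/2}$. Since $l_i(v)\xi=0$, the product rule gives
\[
La_i=l_i(v)R+\big(Ll_i(v)\big)Z+O\big(D(|e|+D)\big).
\]
By \eqref{eq:PD} and \eqref{eq:Psi}, $\pn{La_i}\lesssim\delta+Y^2+\delta X$. Then \eqref{eq:max} and Lemma~\ref{lem:ito}, applied for all $i$, yield
\begin{equation}\label{eq:X}
X\lesssim\delta+Y^2 .
\end{equation}
Next,
\[
L(\xi\cdot Z)=|\xi|^2+\xi\cdot R+Z\cdot L\xi+O\big(D(|e|+D)\big).
\]
Since $|\xi|\lesssim\delta$, we obtain $\pn{|\xi|^2}\lesssim\delta X+\delta^2+\delta Y$ from \eqref{eq:max} and \eqref{eq:Psi}. Also $|e|\lesssim|\xi|+|l_i(v)e|$ and $l_i(v)e=\nabla a_i+O(DX)$. Therefore
\[
Y^2\lesssim\delta^2+X^2\lesssim\delta^2+Y^4 .
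\]
This holds whenever $Y\le1$. For $T_1=0$ we have $Y=0$, and each further time level increases $Y^2$ by at most $\tau\|e\|_\infty^2\lesssim\delta^2$. By induction, $Y\lesssim\delta$ for all $T_1\le T+\tau$.

Now \eqref{eq:X} gives $|Z|\lesssim\delta$ at the nodes. The bound extends to all $(t,x)$, since the difference of the two interpolants has gradient $O(\delta)$.
\end{proof}

\begin{theorem}[Error estimate for the semidiscrete upwind scheme]\label{thm:semi}
Let $\lambda_1(u^*)>0$ and $u_0\in\mathcal D_\delta$, and let $u_h$ solve \eqref{eq:semi}. Then for all $h,t>0$,
\[
\|u_h(t)-S_t^0u_0\|_*\le C\delta\big(h+\sqrt{ht}\big),\qquad\|u_h(t)-S^0_tu_0\|_{L^2}\le C\delta\big(h+\sqrt{ht}\big)^{1/2},
\]
where $C$ depends only on $f$.
\end{theorem}

\begin{proof}
By \cite{Bia03}, $\TV(u_h(t))\lesssim\delta$, and $u_h(t)\to S_t^0u_0$ in $L^1_{\rm loc}$ as $h\to0$. So the second bound follows from the first by \eqref{eq:interp}. Put $T=t$. If $h>cT$, the first bound holds because both primitives equal $\int_0^xu_0-tf(u^*)+O(\delta(h+t))$. We may thus assume that $h\le cT$.

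For fixed $h$ and $T$, the scheme \eqref{eq:semi} and the equations defining $\V^h_{2T}$ are ordinary differential equations in $\ell^\infty$. Their forward Euler approximations converge uniformly as $\tau\to0$. By Lemma~\ref{lem:exact}, the Godunov solution therefore has $\V^h_{2T}\lesssim\delta$ for small $\tau$. Letting $\tau=\tau'\to0$ in Proposition~\ref{prop:step}, we obtain the same proposition for \eqref{eq:semi}.

Define $h_0=h$ and $h_k-h_{k+1}=c\,h_{k+1}\sqrt{h_{k+1}/T}$. Then $h_k\to0$, and $h_{k+1}\lesssim\sqrt T(\sqrt{h_k}-\sqrt{h_{k+1}})$. Consequently, for every $n$,
\begin{equation}\label{eq:chain}
\sup_{[0,T]\times\R}|U_h-U_{h_n}|\lesssim\delta\sum_{k\ge1}h_k\lesssim\delta\sqrt{hT}.
\end{equation}
It remains to let $n\to\infty$.
\end{proof}

\begin{theorem}[Fully discrete error bounds]\label{thm:full}
Let $u_0\in\mathcal D_\delta$ and $h\le cT$, and let Assumption~\ref{ass} hold.
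\begin{itemize}
\item[(a)] Consider the Godunov scheme with $\lambda_1(u^*)>0$, and let $K=\lceil\tau h^{-3/2}T^{1/2}\rceil$. Suppose that the $K$ solutions computed on the mesh $h$ with time steps $k\tau/K$, $k=1,\dots,K$, satisfy $\V^h_{2T}\le\delta$. Then
\begin{equation}\label{eq:rate}
\sup_{t\le T}\|u_h(t)-u(t)\|_*\lesssim\delta\sqrt{hT},
\end{equation}
where $u=S^0u_0$.
\item[(b)] Consider any admissible scheme with $\tau/h$ fixed. Suppose that $\V^{h'}_{2T}\le\delta$ for all mesh sizes $h'\le h$. Then $U_{h'}$ converges uniformly on $[0,T]\times\R$ as $h'\to0$, and \eqref{eq:rate} holds for the spatial derivative $u$ of the limit.
\end{itemize}
If the numerical solutions in question also have total variation $O(\delta)$ on $[0,T]$, then in both cases $u$ is a weak solution and
\[
\sup_{t\le T}\|u_h(t)-u(t)\|_{L^2}\lesssim\delta(hT)^{1/4}.
\]
\end{theorem}

\begin{proof}
In case (a), consecutive time steps differ by $\tau/K\le h\sqrt{h/T}$, so Proposition~\ref{prop:step} applies to each consecutive pair. As in the preceding proof, it also compares the time step $\tau/K$ with the semidiscrete scheme. The sum of these errors is $O(K\delta h)=O(\delta\sqrt{hT})$, and we add the bound of Theorem~\ref{thm:semi}.

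In case (b) we use the chain \eqref{eq:chain}, with a shorter last step to reach any prescribed $h'<h$. The same estimate, started from finer meshes, shows that the family is Cauchy.

The $L^2$ bound follows from \eqref{eq:interp}. In case (b) it gives strong convergence, so $u$ is a weak solution by the Lax--Wendroff theorem.
\end{proof}

\begin{remark}[Identification of the limit]
Part (b) does not by itself show that $u=S^0u_0$. This follows from \cite{BG23} if the total variation is $O(\delta)$, each field is genuinely nonlinear or linearly degenerate, and the scheme satisfies a discrete entropy inequality for a strictly convex entropy.
\end{remark}

\begin{remark}[Optimality]
For linear advection with an initial jump of size $\delta$, the upwind and Lax--Friedrichs solutions are multiples of the distribution function of a random walk with variance of order $ht$. By the central limit theorem, the errors have the exact orders $\delta(ht)^{1/2}$ in $\|\cdot\|_*$ and $\delta(ht)^{1/4}$ in $L^2$. The same holds for a contact discontinuity of the Euler equations, because the flux is affine on the segment joining its two states.
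\end{remark}

\appendix

\section{Estimates for the crossing variation}\label{app:exact}

We prove Lemma~\ref{lem:exact}. Take $\eps=1$ or $h=1$. To treat both cases together, let $\nabla=\partial_x$ in the viscous case, and let $\|\cdot\|_1$ be the norm of $L^1$ or $\ell^1$.

We quote the following facts, which are established in the proofs of the variation bounds in \cite[Sections 3--10]{BB05} and \cite{Bia03}. One has $\|\nabla u(t)\|_1\lesssim\delta$ for all $t$. After a time $\hat t\lesssim\delta^{-2}$, the vector $\partial_xu$ (viscous case) or $\partial_tu$ (semidiscrete case) has a decomposition along travelling waves,
\[
\sum_jy_j\tilde r_j,\qquad\tilde r_j=r_j(u)+O(|y_j|),\qquad|y_j|\lesssim|\nabla u| .
\]
Its components satisfy
\begin{equation}\label{eq:waves}
\partial_ty_j+\partial_x(\tilde\lambda_jy_j)-\partial_{xx}y_j=\phi_j\qquad\text{or}\qquad\partial_ty_j+\nabla(\tilde\lambda_jy_j)=\phi_j,
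\end{equation}
where $\tilde\lambda_j$ is close to $\lambda_j(u^*)$ compared with the gaps between the speeds, and $\int_{\hat t}^\infty\|\phi_j\|_1\,dt\lesssim\delta$.

\emph{Transversal waves.} Suppose that \eqref{eq:waves} holds on a time interval $[t_0,t_1]$, and let $j>i$. Let $W(t,x)$ be the integral or sum of $|y_j|$ over $(-\infty,x]$. Then
\[
L_iW\le(\lambda_i(u)-\tilde\lambda_j)|y_j|+\|\phi_j\|_1\le-c|y_j|+\|\phi_j\|_1 .
\]
For $j<i$ the integral or sum over $(x,\infty)$ satisfies the same final inequality. Hence, on this interval,
\begin{equation}\label{eq:trans}
\pn{y_j}_i\lesssim\|y_j(t_0)\|_1+\int_{t_0}^{t_1}\|\phi_j\|_1\,dt\qquad(j\ne i).
\end{equation}

\emph{Large times.} In the semidiscrete case, $\partial_tu=-A(u)\nabla u+O(|\nabla u|^2)$ with $A(u)$ invertible. So in both cases, for $t\ge\hat t$,
\[
|(A(u)-\lambda_i(u))\nabla u|\lesssim\sum_{j\ne i}|y_j|+|\nabla u|^2 .
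\]
By \eqref{eq:trans}, the sum has norm $O(\delta)$ on $[\hat t,T]$.

\emph{The initial layer.} For $t\le\hat t$ we use instead $y_j=l_j(u^*)\nabla u$. These functions satisfy \eqref{eq:waves} with
\[
\tilde\lambda_j=\lambda_j(u^*),\qquad\phi_j=-l_j(u^*)\nabla^2\big(f(u)-A(u^*)u\big),\qquad\|\phi_j\|_1\lesssim\delta\|\nabla^2u\|_1 .
\]
The heat kernel and the Poisson distribution have total variation $O(t^{-1/2})$. Duhamel's formula therefore gives
\[
\|\nabla^2u(t)\|_1\lesssim\delta t^{-1/2}+\delta\int_0^t(t-s)^{-1/2}\|\nabla^2u(s)\|_1\,ds .
\]
Since $\delta^2\hat t\lesssim1$, the singular Gronwall inequality yields $\|\nabla u(t)\|_\infty\le\|\nabla^2u(t)\|_1\lesssim\delta t^{-1/2}$. Now
\[
|(A(u)-\lambda_i(u))\nabla u|\lesssim\sum_{j\ne i}|y_j|+\delta|\nabla u| .
\]
By \eqref{eq:trans}, the right side has norm $O(\delta+\delta^2\sqrt{\hat t})=O(\delta)$ on $[0,\hat t]$.

\emph{Conclusion.} The norm is subadditive over time intervals, so
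\[
\pn{(A(u)-\lambda_i(u))\nabla u}_i\lesssim\delta+\pn{|\nabla u|^2}_i .
\]
In both cases, $L_iu=-(A(u)-\lambda_i(u))\nabla u+O(|\nabla u|^2)$. Lemma~\ref{lem:ito}, which also holds for $\tau=0$, gives $\pn{|\nabla u|^2}_i\lesssim\delta^2+\delta\pn{|\nabla u|^2}_i$. The last term is finite and can be absorbed, which proves the lemma. \qed

\section{Estimates for the adjoint density}\label{app:fisher}

We prove Lemma~\ref{lem:fisher}. Let $b=\lambda_i(v)$, fix $t\le T$, and let $\sigma\in[0,t]$ denote time running backward from $t$. Let $\rho$ solve
\[
\rho_\sigma=\rho_{xx}+(b\rho)_x,
\]
starting from a translate and dilate $\rho_0$ of the probability density $(\pi\cosh x)^{-1}$. Then
\[
\int\rho_0\,w(t)\,dx=\iint\rho\,\varphi g_{xx},\qquad\iint\rho\,|E|\le\pn E_i\quad\text{for all }E .
\]
It suffices to bound the first integral independently of $\rho_0$.

The function $\psi=\rho_x/\rho$ solves $\psi_\sigma=\psi_{xx}+(2\psi+b)\psi_x+b_x\psi+b_{xx}$ with regular data. It is therefore regular, which justifies the integrations by parts below. The Fisher information $\mathcal I=\int\rho\psi^2$ satisfies the classical identity
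\[
\mathcal I'=-2\int\rho\psi_x^2-2\int\rho\,b_x\psi_x\le-\int\rho\psi_x^2+\int\rho\,b_x^2 .
\]
By Lemma~\ref{lem:shift}, $\iint\rho\,b_x^2\lesssim\delta^2$. Since $\mathcal I=-\int\rho\psi_x$, we have $\mathcal I^2\le\int\rho\psi_x^2$. It follows that $\mathcal I(\sigma)\le\sigma^{-1}+C\delta^2$, and then that $\iint_{\sigma\ge1}\rho\psi_x^2\lesssim1$. The identity $\int\rho\psi^4=-3\int\rho\psi^2\psi_x$ gives $\int\rho\psi^4\le9\int\rho\psi_x^2$. As $\rho_{xx}=\rho(\psi_x+\psi^2)$, we conclude that
\begin{equation}\label{eq:fisher}
\iint_{\sigma\ge1}\rho\,\big(\psi^4+|\rho_{xx}/\rho|^2\big)\lesssim1 .
\end{equation}

The times $\sigma\le1$ contribute at most $\|\varphi\|_\infty\|g_{xx}\|_\infty$. For $\sigma\ge1$ we write
\[
\int\rho\,\varphi g_{xx}=\int\rho_{xx}\,\varphi g+\int\rho\,\psi\varphi_xg-\int\rho\,\varphi_xg_x .
\]
We estimate the three terms by H\"older's inequality for the measure $\rho\,dx\,d\sigma$. Using \eqref{eq:fisher} and $\pn{|g|^4}_i^{1/4}\le\N(g)$, their integrals are bounded by constant multiples of
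\[
\|\varphi\|_\infty\N(g),\qquad\pn{|\varphi_x|^2}_i^{1/2}\N(g),\qquad\pn{|\varphi_x|^2}_i^{1/2}\N(g_x),
\]
respectively. This proves the lemma. \qed

\end{document}
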